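# On the Optimality of Körner–Marton Coding for Asymmetric Sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two transmitters observe correlated sources $X$ and $Y$, and a receiver needs their modulo sum. How many bits must be sent in total? In 1979 Körner and Marton showed that $2H(X\oplus Y)$ bits per symbol suffice, and that this is optimal for symmetric sources. For generic asymmetric sources no matching converse has been known.

We prove that the Körner–Marton sum rate is exactly optimal on open sets of sources: positive sources that are sufficiently correlated, and sources close to a correlated symmetric one. The results hold over every finite field and allow side information at the receiver. We also show that linear structure is necessary: for these sources, without side information, every code that approaches the optimal sum rate is close in entropy to a linear code. The converse uses Marton's polynomial Freiman–Ruzsa conjecture, proved by Gowers, Green, Manners, and Tao.

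## I. Introduction

Two transmitters separately encode memoryless sources $X$ and $Y$. A receiver with side information $Z$ must recover $F=f(X,Y,Z)$ with vanishing block error probability. Orlitsky and Roche [1] solved this problem for one transmitter. For two transmitters, Sefidgaran and Tchamkerten [2] gave inner and outer bounds, and solved the cases of partially invertible functions and conditionally independent sources. Their example of a problem beyond the reach of their inner bound is the modulo sum.

That example is due to Körner and Marton [3]. If both transmitters apply the same linear map, each needs only rate $H(F)$. For doubly symmetric binary sources this meets the cut-set bound, and it can be far below the Slepian–Wolf rate [4]. Han and Kobayashi [5] extended the scheme to larger fields, and Ahlswede and Han [6] combined it with random coding. Sefidgaran, Gohari, and Aref [7] conjectured that the combination never lowers the sum rate below the better of its two ingredients. Kakishima and Watanabe [8] found numerically that its multi-letter version does. Tsujino and Watanabe [9] then determined the binary sources for which Slepian–Wolf coding is optimal: they are exactly those covered by the sufficient condition $H(F)\ge\min\{H(X),H(Y)\}$ of [10, Problem 16.23].

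Little is known about the optimum for the remaining sources. The best outer bound we know of is due to Nair and Wang [11]. It can certify the sum rate $2H(F)$ only when $F$ is independent of one of the sources (see Example 2), and such sources form a set of measure zero.

In this paper we show that the minimum sum rate equals $2H(F|Z)$ for highly correlated positive sources (Theorem 3) and for nearly symmetric sources (Theorem 4). To our knowledge these are the first open sets of sources on which the sum rate of the modulo-sum problem is determined and Slepian–Wolf coding is suboptimal. We also show that near-optimal codes for these sources are nearly linear (Corollary 1). We do not determine the whole rate region, nor the sum rate of every source, and we do not optimize constants.

The proof tracks the information that a message carries about a random subset of its source symbols. If a code beats the Körner–Marton rate, this information must grow very fast with the density of the subset. For linear codes it cannot. An inverse theorem (Theorem 2) transfers this obstruction to arbitrary codes. The theorem rests on the entropic form of Marton's conjecture [12], [13], whose linear error bound is what makes the converse exact.

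Marton's conjecture has been applied to Reed–Muller codes in [14]. Our channel comparisons follow [15]–[17]. The observation $\mathbf T$ in Lemma 4 is an auxiliary receiver in the spirit of [18], and the recursion it yields resembles the one in [19].

Section II contains definitions and tools, Section III the results, and Section IV the proofs. Three elementary lemmas are proved in the Appendix.

## II. Problem Statement and Preliminaries

Let $(X_i,Y_i,Z_i)$, $i\ge1$, be independent copies of $(X,Y,Z)\sim p$. All alphabets are finite, and $X$ and $Y$ take values in a set $G$ of size $q$. Let $F_i=f(X_i,Y_i,Z_i)$. Boldface letters denote vectors of length $n$, and logarithms are binary.

**Definition 1 (Code and Rate Region).** An $(n,R_X,R_Y)$ code consists of messages $U=U(\mathbf X)$ and $V=V(\mathbf Y)$, taking at most $2^{nR_X}$ and $2^{nR_Y}$ values, and an estimate of $\mathbf F$ computed from $(U,V,\mathbf Z)$. We write $P_e$ for the probability that the estimate is wrong. A rate pair is achievable if $P_e\to0$ for some sequence of such codes as $n\to\infty$. The rate region is the closure of the set of achievable pairs.

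Except in Theorem 1 and its proof, $G$ is the additive group of $\mathbb F_q$ and
$$F=X-Y.$$
Replacing $Y$ by $-Y$ gives the sum. A map is *linear* if it is additive, that is, linear over the prime field. For $E\subseteq\{1,\dots,n\}$, $G^E$ is the subgroup of vectors that vanish outside $E$.

Conditioning on $\mathbf Z$ leaves a *product source*: the pairs $(X_i,Y_i)$ are independent but need not be identically distributed. The rest of this section concerns product sources and arbitrary functions $U(\mathbf X)$ and $V(\mathbf Y)$.

**Definition 2 (Distance and Defect).** Let
$$\rho(A,B|C)=H(A|B,C)+H(B|A,C).$$
This distance satisfies the triangle inequality and does not increase under further conditioning. Put
$$\delta=\rho(U,V|\mathbf F),\qquad \Delta=2I(U;V)+\delta .$$
We call $\Delta$ the defect of the encoders.

The chain rule gives
$$H(U)=I(U,V;\mathbf F)+I(U;V)+H(U|V,\mathbf F)-I(V;\mathbf F).\tag{1}$$
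Adding the same identity with $U$ and $V$ exchanged,
$$H(U)+H(V)=2I(U,V;\mathbf F)+\Delta-I(U;\mathbf F)-I(V;\mathbf F).\tag{2}$$
So a code can beat the Körner–Marton sum rate only if $I(U;\mathbf F)+I(V;\mathbf F)$ exceeds its defect.

**Definition 3 (Erasure Profile).** Let $J_t$ contain each index with probability $t$, independently of everything else, and let $\mathbf X_{(t)}=(J_t,\mathbf X_{J_t})$. Define
$$s_X(t)=I(U;\mathbf X_{(t)}),\qquad s_Y(t)=I(V;\mathbf Y_{(t)}),\qquad s=s_X+s_Y .$$

**Definition 4 (Labeling).** A measure on $G^2$ is *symmetric* if it is invariant under $(x,y)\mapsto(x+w,y+w)$ for all $w\in G$. Let $m\ge2$ and $0<\beta,\sigma<1$. An $(m,\beta,\sigma)$-labeling of $(X,Y)$ is a jointly distributed random variable $\Lambda\in\{0,\dots,m\}$ such that:

1. for each $j\ge1$, the law of $(X,Y)$ given $\Lambda\in\{0,j\}$ is symmetric;
2. $P(X=x,Y=y\,|\,\Lambda=l)\ge\beta$ for all $x,y,l$;
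3. $P(X=x,\Lambda=0)\ge\sigma/q$ and $P(X=x)\le1/(\sigma q)$ for all $x$, and likewise for $Y$.

We always write $t_1=1-\sigma^{20}$. Note that $P(\Lambda=0|X=x)\ge\sigma^2$.

**Example 1.** Let $\Theta$ be a symmetric measure with $\Theta\le p\le m\Theta$. Define
$$P(x,y,\Lambda=j)=\frac{p-\Theta}{m-1}\quad(j\ge1),\qquad P(x,y,\Lambda=0)=\Theta-\frac{p-\Theta}{m-1}.$$
These measures sum to $p$, and condition 1 holds. We use two choices of $\Theta$.

(a) Suppose $p(x,y)\ge\mu>0$ and $p(x,x)\ge\alpha$ for all $x,y$. Let $\underline p(x,y)=\min_wp(x+w,y+w)$, and take $\Theta=\underline p/2$ and $m=1+\lceil4/\mu\rceil$. Then $P(x,y,\Lambda=0)\ge\underline p(x,y)/4$ and $p-\Theta\ge\mu/2$. This gives an $(m,\mu/4,\alpha/2)$-labeling. In particular, every positive source has a labeling.

(b) Suppose $p^\circ$ is positive and symmetric, and $|p-p^\circ|\le\tau^2p^\circ$ with $0<\tau\le1/4$. Take $\Theta=(1-\tau)p^\circ$ and $m=2$. Then $P(x,y,\Lambda=0)\ge(1-3\tau)p^\circ(x,y)$. The measure $p-\Theta$ has mass $\tau$ and is at least $\tau(1-\tau)p^\circ$. This gives a $(2,\tfrac14\min p^\circ,1-3\tau)$-labeling.

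For group-valued $A$ and $B$ with independent copies $A'$ and $B'$, the Ruzsa distance is
$$d[A;B]=H(A'-B')-\tfrac12H(A)-\tfrac12H(B).$$
It is symmetric and satisfies the triangle inequality [12]. We use the following result.

**Theorem (Gowers, Green, Manners, and Tao [12], [13, Theorem 1.3]).** *There is a constant $c_q$, independent of $n$, such that for every $G^n$-valued random variable $A$ some subgroup $D\le G^n$ satisfies*
$$d[A;\mathrm{Unif}(D)]\le c_q\,d[A;A].$$

We say that a channel $X\to A$, with a given input law, *retains* a fraction $t$ if $I(W;A)\ge t\,I(W;X)$ for every Markov chain $W-X-A$.

**Lemma 1.** *Let $\mathbf A$ be obtained from $\mathbf X$ through independent channels $X_i\to A_i$.*

a. *The function $s_X(t)/t$ is nondecreasing.*

b. *If for each $i$ there is a distribution $\nu_i$ with $P(A_i=\cdot\,|X_i=x)\ge(1-t)\nu_i$ for all $x$, then $I(U;\mathbf A)\le s_X(t)$.*

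c. *If every channel retains $t$, then $I(U;\mathbf A)\ge s_X(t)$.*

d. *If $A_i\in G$, $P(X_i=x)\ge\alpha$ for all $x$, and $P(A_i\ne X_i)\le\varepsilon$ with $0<\varepsilon\le1$, then channel $i$ retains $1-3\sqrt\varepsilon/\alpha^2$.*

e. *Suppose $X_i$ is uniform and $A_i=X_i-N$, where $N$ is independent of $X_i$ and $|\mathbb E\chi(N)|\ge\zeta$ for every character $\chi$ of $G$. Then channel $i$ retains $\zeta^2/(2q)$.*

**Lemma 2.** *Let $L$ be a linear map on $G^n$.*

a. $\mathbb E\log|L(G^{J_t})|\ge t\log|L(G^n)|$.

b. *If $P(X_i=x)\ge\gamma_i/q$ for all $i,x$, and $J$ contains each $i$ independently with probability $\gamma_i$, then $H(L\mathbf X)\ge\mathbb E\log|L(G^J)|$.*

c. *Suppose $P(X_i=x)\ge\sigma/q$ for all $i,x$. Suppose that, for each $i$, subtracting an independent copy of $F_i$ from a uniform input retains $1-\kappa$, where $\kappa\le\sigma$. Then $H(L\mathbf F)\le H(L\mathbf X|\mathbf X_{(t_0)})$, where $t_0=1-\kappa/\sigma$.*

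**Lemma 3.** *Let $Q$ be the law of a pair $(A,B)$, and suppose $Q\ge\frac1{2k}Q_A\times Q_B$ for an integer $k\ge1$. Then there is a sequence $A^0,B^1,A^1,\dots,B^k,A^k$ in which every adjacent pair has law $Q$ and $A^0$ is independent of $A^k$.*

*Its law can be taken to be a mixture of Markov chains in which each adjacent pair has law $Q_A\times Q_B$ or*
$$Q'=\frac{2kQ-Q_A\times Q_B}{2k-1}.$$

## III. Results

For $F=X-Y$, the Körner–Marton point
$$R_X=R_Y=H(F|Z)\tag{3}$$
lies in the rate region [3], [5]. Both transmitters apply a linear code that compresses $\mathbf F$ for a decoder who knows $\mathbf Z$. All our results concern the converse direction.

### A. Outer Bound

The first bound applies to a class of functions and needs neither a group structure nor positivity.

**Theorem 1 (Outer Bound).** *Suppose $f(x,x,z)$ does not depend on $x$. Suppose that for all $x,z$,*
$$p(x,x|z)\ge\alpha,\qquad P(X\ne Y|Z=z)\le\varepsilon,\tag{4}$$
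*where $0<\varepsilon\le\alpha/2$. Then every achievable pair satisfies*
$$R_X+R_Y\ge2H(F|Z)-\frac{4\varepsilon\log q}{\alpha}\,2^{-\lfloor\alpha^2/(12\sqrt\varepsilon)\rfloor}.$$

For the modulo sum, the gap to (3) therefore vanishes faster than any power of $\varepsilon$. To remove the gap we need information on the structure of the encoders.

### B. Inverse Theorem

If $U=L\mathbf X$ and $V=L\mathbf Y$ for a linear map $L$, then $\delta=0$. The next theorem goes in the opposite direction, with a constant that does not depend on the block length.

**Theorem 2 (Inverse Theorem).** *Consider a product source in which every letter has an $(m,\beta,\sigma)$-labeling. For all functions $U(\mathbf X)$ and $V(\mathbf Y)$ there is a linear map $L$ such that*
$$\rho(U,L\mathbf X)+\rho(V,L\mathbf Y)\le K\big(\delta+s(t_1)\big).$$
*Here $K=C_q\,(m/(\beta\sigma))^{C}$, where $C$ is absolute and $C_q$ depends only on $q$.*

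### C. Optimal Sum Rates

**Theorem 3 (Highly Correlated Sources).** *For every $q$ and $\alpha>0$ there is $c>0$ with the following property. Suppose that (4) holds, that $p(x,y|z)\ge\mu>0$ for all $x,y,z$, and that*
$$\varepsilon\log^2(1/\mu)\le c.$$
*Then $\theta=4\varepsilon/\alpha$ is at most $1/2$, and every achievable pair satisfies*
$$\lambda R_X+R_Y\ge(1+\lambda)H(F|Z)\qquad\text{for all }\lambda\in[\theta,1/\theta].\tag{5}$$
*In particular, the minimum sum rate is $2H(F|Z)$, and it is attained only at the point (3).*

**Theorem 4 (Nearly Symmetric Sources).** *For each $z$, let $p^\circ(\cdot,\cdot|z)$ be a positive symmetric law under which $X-Y$ has no vanishing Fourier coefficient. Let $0<\theta\le1/2$. There is $\tau>0$ such that (5) holds for every achievable pair whenever*
$$|p(x,y|z)-p^\circ(x,y|z)|\le\tau^2p^\circ(x,y|z)\qquad\text{for all }x,y,z.$$
*In particular, the minimum sum rate of these sources is $2H(F|Z)$.*

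**Corollary 1 (Optimal Codes Are Linear).** *Suppose $Z$ is constant and the source is as in Theorem 3 or Theorem 4. There is $K'$, depending only on the source, such that for every $(n,R_X,R_Y)$ code some linear map $L$ satisfies*
$$\rho(U,L\mathbf X)+\rho(V,L\mathbf Y)\le K'\big[n(R_X+R_Y-2H(F))+2nP_e\log q+2\big].$$

Thus, along any reliable sequence of codes that approaches the optimal sum rate, the messages are the syndromes of one linear code, up to relabeling and $o(n)$ bits.

**Example 2.** Every positive binary source can be written as
$$p(x,y)=\begin{bmatrix}(1-\varepsilon)a&\varepsilon b\\ \varepsilon(1-b)&(1-\varepsilon)(1-a)\end{bmatrix},\qquad a,b,\varepsilon\in(0,1).$$
Let $h$ be the binary entropy function. By Theorem 3, for every fixed $(a,b)$ the minimum sum rate is exactly $2h(\varepsilon)$ once $\varepsilon$ is small enough. By Theorem 4, the same is true for every fixed $\varepsilon\ne1/2$ once $(a,b)$ is close enough to $(1/2,1/2)$.

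Suppose $a\notin\{b,1-b\}$, so that $I(F;X)$ and $I(F;Y)$ are positive. The Nair–Wang bound [11] consists of the inequalities
$$R_X+\lambda R_Y\ge H(X,Y)+\min_{W-X-Y}\big[\lambda H(F|W)-H(Y|W)\big],\qquad\lambda\ge1,$$
and their mirror images. Taking $W$ constant, and then $W=X$, shows that the right side is at most
$$\min\big\{(1+\lambda)H(F)-I(F;Y),\ \ H(X)+\lambda H(F)-\lambda I(F;X)\big\}.$$
Use the first expression for bounded $\lambda$ and the second for large $\lambda$. It follows that $R_X=R_Y=H(F)-\gamma$ satisfies all these inequalities for some $\gamma>0$. Hence that bound is strictly loose for these sources wherever Theorem 3 or Theorem 4 applies.

The weights in (5) cannot be arbitrary for these sources, since the Slepian–Wolf corner has $R_X=H(X|Y)<H(F)$.

## IV. Analysis

We begin with the growth of the erasure profile.

**Lemma 4.** *Consider a product source with $P(X_i=Y_i=x)\ge\alpha$ and $P(X_i\ne Y_i)\le\varepsilon$ for all $i,x$, where $0<\varepsilon\le\alpha/2$. Let each $F_i$ be a function of $(X_i,Y_i)$ that is constant on the diagonal. Put $\kappa=3\sqrt\varepsilon/\alpha^2$. Then*
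$$I(U;\mathbf F)+I(V;\mathbf F)\le s(\varepsilon/\alpha),\tag{6}$$
*and for $0\le t\le1-2\kappa$,*
$$s(t+2\kappa)-\Delta\ge2\big(s(t)-\Delta\big).\tag{7}$$

*Proof.* Given any value of $X_i$, or of $Y_i$, the variable $F_i$ takes its diagonal value with probability at least $1-\varepsilon/\alpha$. Lemma 1b gives (6).

Let $T_i=X_i$ if $X_i=Y_i$. Otherwise let $T_i$ be a fresh sample from the law of $X_i$ given $X_i=Y_i$. Then $\mathbf T$ is independent of $\mathbf F$, and $T_i$ differs from each of $X_i$ and $Y_i$ with probability at most $\varepsilon$.

Let $\mathbf T'=\mathbf T_{(t+\kappa)}$. By Lemma 1d, the channels $X_i\to T_i'$ and $Y_i\to T_i'$ retain $(t+\kappa)(1-\kappa)\ge t$. Lemma 1c gives
$$I(U;\mathbf T')+I(V;\mathbf T')\ge s(t).$$
Since $\mathbf T'$ is independent of $\mathbf F$,
$$I(U,V;\mathbf F)\le I(U,V;\mathbf F|\mathbf T')\le I(V;\mathbf F|\mathbf T')+H(U|\mathbf T').$$
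Rearranging and using (1),
$$\begin{aligned}
I(U;\mathbf T')+I(V;\mathbf T')&\le H(U)-I(U,V;\mathbf F)+I(V;\mathbf F,\mathbf T')\\
&\le I(U;V)+H(U|V,\mathbf F)+I(V;\mathbf F,\mathbf T').
\end{aligned}$$
Given any value of $Y_i$, the event that $F_i$ takes its diagonal value and $T_i$ is erased has probability at least $1-\varepsilon/\alpha-(t+\kappa)\ge1-t-2\kappa$. By Lemma 1b, $I(V;\mathbf F,\mathbf T')\le s_Y(t+2\kappa)$. Therefore
$$s(t)\le I(U;V)+H(U|V,\mathbf F)+s_Y(t+2\kappa).$$
Adding the mirror inequality gives $2s(t)\le\Delta+s(t+2\kappa)$, which is (7). ∎

**Proof of Theorem 1.** Condition on a value of $\mathbf Z$. Apply (7) $j=\lfloor1/(4\kappa)\rfloor$ times, starting from $t=1/2$. Since $s\le2n\log q$, we get
$$s(1/2)\le\Delta+2^{1-j}n\log q.$$
By (6) and Lemma 1a,
$$I(U;\mathbf F)+I(V;\mathbf F)\le\frac{2\varepsilon}\alpha s(1/2)\le\Delta+\frac{4\varepsilon}\alpha2^{-j}n\log q .$$
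Substitute this in (2) and average over $\mathbf Z$. The theorem follows because $H(U|\mathbf Z)+H(V|\mathbf Z)\le n(R_X+R_Y)$ and, by Fano's inequality, $I(U,V;\mathbf F|\mathbf Z)=nH(F|Z)-o(n)$. ∎

To prove Theorem 2 we need two more lemmas. We write $A\lesssim B$ if $A\le KB$ for some $K$ of the form stated in that theorem. The first lemma finds linear structure on a set of symmetric coordinates.

**Lemma 5.** *Consider a product source whose letter probabilities are all at least $\beta$, and whose letters in a set $E$ have symmetric laws. There is a subgroup $D\le G^E$ such that*
$$\rho(U,\mathbf X\bmod D\,|\,\mathbf X_{E^c})+\rho(V,\mathbf Y\bmod D\,|\,\mathbf Y_{E^c})\lesssim\delta .$$

*Proof.* Let $W$ be uniform on $G^E$. For fixed $a,b\in G^n$, put $U_a=U(a+W)$ and $V_b=V(b+W)$. Let $(A,B)$ have the law of $(\mathbf X,\mathbf Y)$ and be independent of $W$. By symmetry, $(A+W,B+W)$ also has this law. Hence
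$$\mathbb E_{A,B}\,\rho(U_A,V_B)=\rho\big(U(A+W),V(B+W)\,|\,A,B\big)\le\delta .\tag{8}$$

Apply Lemma 3 independently in each coordinate, with $k=\lceil1/\beta\rceil$, and sum (8) along the resulting sequence. This gives $\mathbb E\,\rho(U_A,U_{A'})\le2k\delta$ for independent copies $A$ and $A'$. Fix $a$ such that
$$\mathbb E\,\rho(U_a,U_A)\le2k\delta.\tag{9}$$
Let $g\in G^E$. Then $A+g$ has the law of $A$, and $\rho(U_{a+g},U_{A+g})=\rho(U_a,U_A)$. The triangle inequality gives
$$\rho(U_a,U_{a+g})\le4k\delta\qquad\text{for all }g\in G^E.$$

Let $W'$ be an independent copy of $W$, and put $\Pi=U(a+W)$ and $\Pi'=U(a+W')$. Let $W_u$ denote $W$ conditioned on $\Pi=u$. Draw $u$ and $u'$ independently from the law of $\Pi$. Since $W'-W$ is uniform and independent of $W$,
$$\mathbb E\,d[W_u;W_{u'}]=H(W'-W|\Pi,\Pi')-H(W|\Pi)=H(\Pi'|\Pi,W'-W)\le4k\delta .$$
Choose $u_0$ with $\mathbb E_u\,d[W_{u_0};W_u]\le4k\delta$. Then $d[W_{u_0};W_{u_0}]\le8k\delta$. The theorem of Gowers, Green, Manners, and Tao, applied to $W_{u_0}$, and the triangle inequality give a subgroup $D\le G^E$ with
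$$\mathbb E_u\,d[W_u;\mathrm{Unif}(D)]\le(4+8c_q)k\delta.$$
Writing $\bar W=W\bmod D$, the left side equals
$$H(\bar W|\Pi)+\tfrac12\big(H(\Pi)-H(\bar W)\big)=\tfrac12\rho(\Pi,\bar W).$$
With (8) and (9), this gives $\mathbb E\,\rho(U_A,\bar W)\lesssim\delta$ and $\mathbb E\,\rho(V_B,\bar W)\lesssim\delta$.

Finally, realize $\mathbf X$ as $A+W$. Given $A$, the variables $\bar W$ and $\mathbf X\bmod D$ determine each other. Moreover, $A_{E^c}=\mathbf X_{E^c}$, and $A_E$ is independent of $\mathbf X$. Thus
$$\mathbb E\,\rho(U_A,\bar W)=\rho(U,\mathbf X\bmod D\,|\,\mathbf X_{E^c}).$$
The same argument applies to $V$. ∎

The second lemma shows that subgroups describing the same message nearly coincide, even though $\mathbf X$ is not uniform.

**Lemma 6.** *Let $(X_i,\Omega_i)$ be independent pairs with $P(X_i=x)\le1/(\sigma q)$ for all $i,x$. Let $D_1,\dots,D_l\le G^n$ be functions of $\boldsymbol\Omega$, with intersection $D^*$. Suppose that for each $i$:*

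1. *some value $\omega_i$ satisfies $P(X_i=x,\Omega_i=\omega_i)\ge\sigma^9/q$ for all $x$;*
2. *for every value of $\boldsymbol\Omega$, either $P(X_i=x|\Omega_i)\ge\gamma$ for all $x$, or $G^{\{i\}}\le D^*$.*

*Put $r=\sum_j\rho(U,\mathbf X\bmod D_j|\boldsymbol\Omega)$. Then for each $j$,*
$$\mathbb E\log[D_j:D^*]\le r+\frac{r+s_X(t_1)}\gamma .$$

*Proof.* Let $L$ be the quotient map by $D^*$. Then $L\mathbf X$ is equivalent to the tuple $(\mathbf X\bmod D_j)_j$. Hence $H(L\mathbf X|U,\boldsymbol\Omega)\le r$, and
$$H(L\mathbf X|\boldsymbol\Omega)\le H(\mathbf X\bmod D_j|\boldsymbol\Omega)+r\le\mathbb E\log[G^n:D_j]+r .\tag{10}$$

Given $\boldsymbol\Omega$, draw a set $J$ independently of $\mathbf X$ as follows. Each index $i$ with $\Omega_i=\omega_i$ is included independently with probability $\sigma^9/P(\Omega_i=\omega_i)$, and no other index is included. By condition 1 and Lemma 2b,
$$\mathbb E\log|L(G^J)|\le H(L\mathbf X|\boldsymbol\Omega).\tag{11}$$

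Let $\bar L$ be $L$ followed by the quotient by $L(G^J)$. Given $(\boldsymbol\Omega,J)$, the variable $\bar L\mathbf X$ is a function of $L\mathbf X$ and also a function of $\mathbf X_{J^c}$. By condition 2 and Lemma 2a–b,
$$\begin{aligned}
\gamma\,\mathbb E\log|\bar L(G^n)|&\le H(\bar L\mathbf X|\boldsymbol\Omega,J)\\
&\le I(L\mathbf X;\mathbf X_{J^c}|\boldsymbol\Omega,J)\\
&\le r+I(U;\boldsymbol\Omega,J,\mathbf X_{J^c}).
\end{aligned}\tag{12}$$
Given any value of $X_i$, the outcome "$\Omega_i=\omega_i$ and $i\in J$" has probability at least $\sigma^{10}\sigma^9$. By Lemma 1b, the last term of (12) is at most $s_X(t_1)$.

Since $[G^n:D^*]=|L(G^J)|\cdot|\bar L(G^n)|$, the lemma follows from (10)–(12). ∎

**Proof of Theorem 2.** Label the letters independently, and put $e=\delta+s(t_1)$. Let
$$E_j=\{i:\Lambda_i=j\},\qquad O=E_1\cup\dots\cup E_m,\qquad O_j=O\setminus E_j .$$

*Step 1: local subgroups.* Fix $j\ge1$ and condition only on the set $E_0\cup E_j$. The source is then a product source that is symmetric on this set, and on average the conditioning does not increase $\delta$. Lemma 5 gives a subgroup $D_j\le G^{E_0\cup E_j}$ that depends only on this set. Conditioning further on $\boldsymbol\Lambda$, we obtain
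$$\rho(U,\mathbf X\bmod D_j|\mathbf X_{O_j},\boldsymbol\Lambda)+\rho(V,\mathbf Y\bmod D_j|\mathbf Y_{O_j},\boldsymbol\Lambda)\lesssim\delta .\tag{13}$$

*Step 2: gluing.* Let $D_{\boldsymbol\Lambda}=D_1+\dots+D_m$. We show that
$$\rho(U,\mathbf X\bmod D_{\boldsymbol\Lambda}|\boldsymbol\Lambda)+\rho(V,\mathbf Y\bmod D_{\boldsymbol\Lambda}|\boldsymbol\Lambda)\lesssim e.\tag{14}$$
The two terms are handled in the same way, so we treat the first. In this step every entropy is conditioned on $\boldsymbol\Lambda$, which we omit from the notation. Put $M=\mathbf X\bmod D_{\boldsymbol\Lambda}$.

Since $P(\Lambda_i=0|X_i=x)\ge\sigma^2$, Lemma 1b gives $I(U;\mathbf X_O)\le s_X(t_1)$. Since $M$ is a function of each $\mathbf X\bmod D_j$, (13) gives $H(M|U,\mathbf X_{O_j})\lesssim\delta$. By the chain rule,
$$H(M|U)=H(M|U,\mathbf X_O)+\sum_{j=1}^mI(M;\mathbf X_{E_j}|U,\mathbf X_{E_1},\dots,\mathbf X_{E_{j-1}}).$$
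The vectors $\mathbf X_{E_j}$ and $\mathbf X_{O_j}$ are independent, so the $j$th summand is at most
$$I(M,U;\mathbf X_{E_j}|\mathbf X_{O_j})\le I(U;\mathbf X_O)+H(M|U,\mathbf X_{O_j}).$$
Therefore $H(M|U)\lesssim e$.

To bound $H(U|M)$, let $D_j^0=D_j\cap G^{E_0}$ and $D^0=D_{\boldsymbol\Lambda}\cap G^{E_0}$. On $E_j$, a sum $d_1+\dots+d_m$ with $d_l\in D_l$ agrees with $d_j$. It follows that
$$D^0=D_1^0+\dots+D_m^0.$$

Apply Lemma 6 to the subgroups $D_j^0+G^O$, with $\boldsymbol\Omega=(\boldsymbol\Lambda,\mathbf X_O)$, with $\omega_i$ the label $0$, and with $\gamma=\beta$. Given $\mathbf X_O$, the cosets of $\mathbf X$ modulo $D_j^0+G^O$ and modulo $D_j$ determine each other, so $r\lesssim\delta$ by (13). We obtain
$$\mathbb E\log[D^0:D_1^0]\le\sum_j\mathbb E\log\Big[D_j^0:\bigcap_lD_l^0\Big]\lesssim e .$$
The pair $(M,\mathbf X_O)$ is equivalent to $\mathbf X\bmod D^0$. Using (13) again,
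$$H(U|M,\mathbf X_O)\le H(U|\mathbf X\bmod D_1^0)+\mathbb E\log[D^0:D_1^0]\lesssim e.$$
Finally,
$$H(U|M)\le H(U|M,\mathbf X_O)+I(U;\mathbf X_O)+H(M|U)\lesssim e.$$
This proves (14).

*Step 3: one subgroup for all labels.* Let $Q$ be the law of $(\Lambda_i,X_i)$. Then
$$\beta\le Q(l|x)/Q(l)\le1/\beta,\qquad Q(0|x)\ge\sigma^2.$$
Apply Lemma 3 independently in each coordinate, with $k=\lceil1/(\beta\sigma^2)\rceil$. This produces a sequence $\boldsymbol\Lambda^0,\mathbf X^1,\boldsymbol\Lambda^1,\dots,\mathbf X^k,\boldsymbol\Lambda^k$ with independent endpoints. Since $1/(2k)\le\beta\sigma^2/2$, the law $Q'$ of that lemma satisfies
$$\beta/2\le Q'(l|x)/Q(l)\le2/\beta,\qquad Q'(0|x)\ge\frac{2k\sigma^2-1}{2k-1}\ge\sigma^4.$$
The product of the marginals satisfies the same bounds.

Fix $j$ and let $\Omega_i=(\Lambda_i^{j-1},\Lambda_i^j)$. In each Markov chain of the mixture, these two labels are independent given $X_i^j$. Therefore
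$$P\big(X_i^j=x,\Omega_i=(0,0)\big)\ge\sigma^9/q,\qquad P(X_i^j=x|\Omega_i)\ge\beta^5/16.$$

For subgroups, define the metric
$$\operatorname{dist}(D,D')=\log[D:D\cap D']+\log[D':D\cap D'].$$
It bounds $\rho(A\bmod D,A\bmod D')$ for every random vector $A$. Lemma 6, applied to $\mathbf X^j$, and (14) give
$$\mathbb E\operatorname{dist}(D_{\boldsymbol\Lambda^{j-1}},D_{\boldsymbol\Lambda^j})\lesssim e.$$
Sum over $j$ and fix a suitable value of $\boldsymbol\Lambda^0$. This gives a deterministic subgroup $D$ with $\mathbb E\operatorname{dist}(D,D_{\boldsymbol\Lambda})\lesssim e$. Let $L$ be the quotient map by $D$. By (14),
$$\rho(U,L\mathbf X|\boldsymbol\Lambda)+\rho(V,L\mathbf Y|\boldsymbol\Lambda)\lesssim e.\tag{15}$$

*Step 4: removing the labels.* Let $S=(U,L\mathbf X)$, $W_i=(S,\Lambda_1,\dots,\Lambda_{i-1})$, and $t=1-\sigma^2$. Then $W_i-X_i-\Lambda_i$ is a Markov chain. The label $\Lambda_i$ can be generated from an observation that reveals $X_i$ with probability $t$ and is otherwise an erasure. So $I(W_i;\Lambda_i)\le t\,I(W_i;X_i)$, or equivalently
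$$\sigma^2I(W_i;\Lambda_i)\le t\,I(W_i;X_i|\Lambda_i).$$
Summing over $i$ and using the independence of the letters,
$$\begin{aligned}
\sigma^2I(S;\boldsymbol\Lambda)&\le t\sum_iI(S;X_i|\boldsymbol\Lambda)\\
&\le I(S;\mathbf X_{(t)}|\boldsymbol\Lambda)\\
&\le H(L\mathbf X|U,\boldsymbol\Lambda)+I(U;\boldsymbol\Lambda,\mathbf X_{(t)}).
\end{aligned}$$
By Lemma 1b, the last term is at most $s_X(1-\sigma^4)\le s_X(t_1)$. With (15), this gives $I(S;\boldsymbol\Lambda)\lesssim e$. Hence
$$\rho(U,L\mathbf X)\le\rho(U,L\mathbf X|\boldsymbol\Lambda)+2I(S;\boldsymbol\Lambda)\lesssim e.$$
The same argument, with the same $L$, applies to $V$. ∎

The inverse theorem limits the growth of the erasure profile.

**Lemma 7.** *In the setting of Theorem 2, let $\kappa$ and $t_0=1-\kappa/\sigma$ be as in Lemma 2c. Then*
$$s(t_0)\le\Delta+4K\big(\Delta+s(t_1)\big).\tag{16}$$

*Proof.* Take $L$ from Theorem 2 and put $r=\rho(U,L\mathbf X)+\rho(V,L\mathbf Y)$. Since $L\mathbf F=L\mathbf X-L\mathbf Y$,
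$$\begin{aligned}
H(\mathbf F|L\mathbf F)&\le H(\mathbf F|L\mathbf X,L\mathbf Y)+I(\mathbf F;L\mathbf X)\\
&\le H(\mathbf F|U,V)+I(U;\mathbf F)+r.
\end{aligned}$$
Thus $H(L\mathbf F)\ge I(U,V;\mathbf F)-I(U;\mathbf F)-r$. By Lemma 2c,
$$H(U|\mathbf X_{(t_0)})\ge H(L\mathbf X|\mathbf X_{(t_0)})-r\ge H(L\mathbf F)-r.$$
Therefore
$$s_X(t_0)\le H(U)-I(U,V;\mathbf F)+I(U;\mathbf F)+2r.$$
Adding the mirror inequality and using (2) gives $s(t_0)\le\Delta+4r$. Since $\delta\le\Delta$, Theorem 2 now gives (16). ∎

**Proof of Theorem 3.** Condition on a value of $\mathbf Z$. It suffices to prove
$$I(U;\mathbf F)+I(V;\mathbf F)\le\theta\Delta.\tag{17}$$
Indeed, for $1\le\lambda\le1/\theta$, identity (1), its mirror image, and (17) give
$$\lambda H(U)+H(V)\ge(1+\lambda)I(U,V;\mathbf F)+(1-\lambda\theta)\Delta\ge(1+\lambda)I(U,V;\mathbf F).$$
Averaging over $\mathbf Z$ and applying Fano's inequality yields (5) for these $\lambda$. Exchanging the transmitters covers $\theta\le\lambda\le1$.

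Use the labeling of Example 1(a). Then $\sigma=\alpha/2$, $t_1\ge1/2$, and $K\le C(q,\alpha)\,\mu^{-2C}$. Let $\kappa=3\sqrt\varepsilon/\alpha^2$. Since $\mu\le1/4$, we have $\varepsilon\le c/4$. So for small $c$ we have $\theta\le1/2$ and $\kappa\le\sigma^{21}/2$. A uniform input has probabilities $1/q\ge\alpha$, so by Lemma 1d this $\kappa$ satisfies the hypothesis of Lemma 2c. Hence (16) holds.

We have $t_0-t_1\ge\sigma^{20}/2$. Thus (7) can be applied $j=\lfloor\sigma^{20}/(4\kappa)\rfloor$ times between $t_1$ and $t_0$. Together with (16), this gives
$$2^j\big(s(t_1)-\Delta\big)\le s(t_0)-\Delta\le4K\big(\Delta+s(t_1)\big).\tag{18}$$
The hypothesis on $\varepsilon$ gives
$$j\ge\frac{\sigma^{20}\alpha^2}{12\sqrt c}\log\frac1\mu-1 .$$
Hence $2^j\ge12K$ if $c=c(q,\alpha)$ is small enough. If $s(t_1)>2\Delta$, the left side of (18) would exceed $6Ks(t_1)$, and the right side would be less than $6Ks(t_1)$. So
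$$s(t_1)\le2\Delta.\tag{19}$$
By (6) and Lemma 1a,
$$I(U;\mathbf F)+I(V;\mathbf F)\le\frac{\varepsilon}{\alpha t_1}s(t_1)\le\frac{4\varepsilon}\alpha\Delta ,$$
which is (17). ∎

**Proof of Theorem 4.** Again we condition on $\mathbf Z$ and prove (17). Use the labeling of Example 1(b), with $\sigma=1-3\tau$ and a common $\beta$ for all $z$. As $\tau\to0$, the constant $K$ stays bounded and $t_1\to0$.

For all small $\tau$, the Fourier coefficients of each $F_i$ have modulus at least some fixed $\zeta>0$. By Lemma 1e, we may take $\kappa=1-\zeta^2/(2q)$ in Lemma 7. Then $t_0\to\zeta^2/(2q)>0$. Choose $\tau$ so small that
$$2(1+4K)\,t_1/t_0\le\theta .$$
By Lemma 1a, $s(t_1)\le(t_1/t_0)s(t_0)$, so $4Ks(t_1)\le s(t_0)/2$. Now (16) gives $s(t_0)\le2(1+4K)\Delta$, and therefore
$$s(t_1)\le\theta\Delta.\tag{20}$$

Given any value of $X_i$ or of $Y_i$, the law of $F_i$ is at least $(1-\tau^2)/(1+\tau^2)\ge1-t_1$ times its law under $p^\circ$. By Lemma 1b,
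$$I(U;\mathbf F)+I(V;\mathbf F)\le s(t_1).$$
With (20), this proves (17). ∎

**Proof of Corollary 1.** By (2), (17) with $\theta\le1/2$, and Fano's inequality,
$$\Delta/2\le H(U)+H(V)-2I(U,V;\mathbf F)\le n(R_X+R_Y-2H(F))+2nP_e\log q+2.$$
By (19) or (20), $\delta+s(t_1)\le3\Delta$. Theorem 2 gives the claim with $K'=6K$. ∎

## References

[1] A. Orlitsky and J. R. Roche, "Coding for computing," *IEEE Trans. Inf. Theory*, vol. 47, 2001.

[2] M. Sefidgaran and A. Tchamkerten, "On computing a function of correlated sources," arXiv:1107.5806.

[3] J. Körner and K. Marton, "How to encode the modulo-two sum of binary sources," *IEEE Trans. Inf. Theory*, vol. 25, 1979.

[4] D. Slepian and J. K. Wolf, "Noiseless coding of correlated information sources," *IEEE Trans. Inf. Theory*, vol. 19, 1973.

[5] T. S. Han and K. Kobayashi, "A dichotomy of functions $F(X,Y)$ of correlated sources $(X,Y)$," *IEEE Trans. Inf. Theory*, vol. 33, 1987.

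[6] R. Ahlswede and T. S. Han, "On source coding with side information via a multiple-access channel and related problems in multi-user information theory," *IEEE Trans. Inf. Theory*, vol. 29, 1983.

[7] M. Sefidgaran, A. Gohari, and M. R. Aref, "On Körner–Marton's sum modulo two problem," *Iran Workshop on Communication and Information Theory*, 2015.

[8] Kakishima and S. Watanabe, "A numerical study of multi-letter Ahlswede–Han scheme for modulo-sum problem," as reported in [9].

[9] Y. Tsujino and S. Watanabe, "The condition for structured coding to improve random coding in the binary modulo-sum problem," arXiv:2606.25570.

[10] I. Csiszár and J. Körner, *Information Theory: Coding Theorems for Discrete Memoryless Systems*, 2nd ed., Cambridge University Press, 2011.

[11] C. Nair and Y. N. Wang, "On optimal weighted-sum rates for the modulo sum problem," *Proc. IEEE ISIT*, 2020.

[12] W. T. Gowers, B. Green, F. Manners, and T. Tao, "On a conjecture of Marton," *Ann. of Math.*, vol. 201, 2025.

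[13] W. T. Gowers, B. Green, F. Manners, and T. Tao, "Marton's conjecture in abelian groups with bounded torsion," arXiv:2404.02244.

[14] E. Abbe, C. Sandon, V. Shashkov, and M. Viazovska, "Polynomial Freiman–Ruzsa, Reed–Muller codes and Shannon capacity," arXiv:2411.13493.

[15] J. Körner and K. Marton, "Comparison of two noisy channels," in *Topics in Information Theory*, North-Holland, 1977.

[16] A. Samorodnitsky, "On the entropy of a noisy function," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

[17] Y. Polyanskiy and Y. Wu, "Strong data-processing inequalities for channels and Bayesian networks," in *Convexity and Concentration*, Springer, 2017.

[18] A. Gohari and C. Nair, "Outer bounds for multiuser settings: The auxiliary receiver approach," *IEEE Trans. Inf. Theory*, vol. 68, 2022.

[19] H. Sun and S. A. Jafar, "The capacity of private information retrieval," *IEEE Trans. Inf. Theory*, vol. 63, 2017.

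## Appendix

**Proof of Lemma 1.**

a. By the chain rule and independence,
$$s_X(t)=t\sum_i\mathbb E_{J_t}\,I\big(U,\mathbf X_{J_t\cap\{1,\dots,i-1\}};X_i\big).$$
Each summand is nondecreasing in $t$.

b. The vector $\mathbf A$ can be generated from $\mathbf X_{(t)}$. On an erasure, sample $A_i$ from $\nu_i$. On seeing $x$, sample it from $[P(\cdot|x)-(1-t)\nu_i]/t$. The claim follows by data processing.

c. Let $\mathbf B=\mathbf X_{(t)}$, and replace $B_i$ by $A_i$ one coordinate at a time. With $W_i=(U,A_{<i},B_{>i})$, the $i$th replacement changes the mutual information with $U$ by
$$I(W_i;A_i)-I(W_i;B_i)=I(W_i;A_i)-t\,I(W_i;X_i)\ge0.$$

d. We drop the index $i$ and use natural logarithms. Fix a value $w$ of $W$. Let
$$\varphi(x)=\frac{P(x|w)}{P(x)},\qquad M=\max_x|\varphi(x)-1|,\qquad\psi(r,b)=r\ln\frac rb-r+b\le\frac{(r-b)^2}b.$$
The contribution of $w$ to $I(W;X)$ is at least $2\alpha^2M^2$, by Pinsker's inequality. Its contribution to $I(W;X)-I(W;A)$ is
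$$\mathbb E\,\psi\big(\varphi(X),\mathbb E[\varphi(X)|A]\big).$$
The conditional mean minimizes this expression among functions of $A$, so we get an upper bound by replacing it with
$$b(A)=(1-\sqrt\varepsilon)\varphi(A)+\sqrt\varepsilon\ \ge\ \sqrt\varepsilon.$$
The difference $|\varphi(X)-b(A)|$ is at most $\sqrt\varepsilon M$ when $A=X$, and at most $2M$ otherwise. So the contribution is at most
$$\frac{\varepsilon M^2+4\varepsilon M^2}{\sqrt\varepsilon}=5\sqrt\varepsilon M^2.$$
Averaging over $w$ gives $I(W;X)-I(W;A)\le\frac{5\sqrt\varepsilon}{2\alpha^2}I(W;X)$.

e. Let $\pi$ and $\pi'$ be the laws of $X_i$ and $A_i$ given $W=w$, and let $u$ be the uniform law. With natural logarithms, Pinsker's inequality, Parseval's identity, and the bound $\mathrm{KL}\le\chi^2$ give
$$\mathrm{KL}(\pi'\|u)\ge\tfrac12\|\pi'-u\|_2^2\ge\tfrac{\zeta^2}2\|\pi-u\|_2^2\ge\tfrac{\zeta^2}{2q}\,\mathrm{KL}(\pi\|u).$$
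Average over $w$. ∎

**Proof of Lemma 2.**

a. Add the coordinates of $J_t$ in increasing order. When $i\in J_t$, the logarithm of the size of the image grows by at least as much as it would if all earlier coordinates were present. The latter increments sum to $\log|L(G^n)|$.

b. Each $X_i$ can be generated by choosing a uniform symbol with probability $\gamma_i$ and sampling from a residual law otherwise. Let $J$ be the set of coordinates where the uniform choice is made. Then
$$H(L\mathbf X)\ge H(L\mathbf X|J,\mathbf X_{J^c})=\mathbb E\log|L(G^J)|.$$

c. Let $\mathbf X^\circ$ be uniform and independent of $\mathbf F$. Lemma 1c, applied to the function $L\mathbf X^\circ$, gives
$$H(L\mathbf F)=H(L\mathbf X^\circ|\mathbf X^\circ-\mathbf F)\le H(L\mathbf X^\circ|\mathbf X^\circ_{(1-\kappa)})=\mathbb E\log|L(G^{J_\kappa})|.$$
Now condition on $\mathbf X_{(t_0)}$, and apply part b with $\gamma_i=\sigma$ on the erased coordinates and $\gamma_i=0$ elsewhere. Since $(1-t_0)\sigma=\kappa$, we get
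$$H(L\mathbf X|\mathbf X_{(t_0)})\ge\mathbb E\log|L(G^{J_\kappa})|.$$
The two inequalities give the claim. ∎

**Proof of Lemma 3.** By hypothesis, $Q'$ is a probability law with the same marginals as $Q$. Choose one of the $2k$ adjacent pairs uniformly at random. Given this choice, let the sequence be the Markov chain in which the chosen pair has law $Q_A\times Q_B$ and every other pair has law $Q'$. Each adjacent pair then has unconditional law $Q$. For every choice the endpoints have law $Q_A\times Q_A$, so they are independent. ∎
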